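\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\af}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[AF crossed products of AF algebras]{AF crossed products of AF algebras}
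\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graph $C^*$-algebras, labeled graph $C^*$-algebras and the $C^*$-algebras of $2$-graphs without cycles are stably isomorphic to crossed products $A\rtimes_\af\Z$ with $A$ approximately finite dimensional (AF). We determine when such a crossed product is itself AF, with no assumption on the ideals, unit or traces of $A$. The main step is a Rokhlin theorem for all AF algebras: an automorphism has the Rokhlin property if and only if it is strongly outer, and if and only if its crossed product has real rank zero. As applications we answer the question of Evans and Sims on AF higher-rank graph algebras for row-finite $2$-graphs without sources, and we show that Condition (K) is equivalent to real rank zero for labeled graph $C^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

Kumjian, Pask and Raeburn \cite{KPR} proved that the $C^*$-algebra of a directed graph is AF precisely when the graph contains no loop. For the later generalizations of graph algebras the same problem is much harder. Jeong, Kang and Kim \cite{JKK} studied it for labeled graphs. They obtained a necessary condition and a sufficient one, and showed by examples that the natural meanings of ``no loops'' no longer agree. Evans and Sims \cite{ES} studied it for higher-rank graphs. They proved that an AF algebra can only come from a graph without cycles, that the converse fails, and they left the problem open already in rank two.

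A labeled graph algebra carries a circle action whose fixed point algebra is AF, and so does the algebra of a $2$-graph without cycles. By Takai duality, every such algebra is stably isomorphic to $A\rtimes_\af\Z$ for an AF algebra $A$. Brown \cite{Br} determined when this crossed product embeds in an AF algebra. Here we determine when it \emph{is} an AF algebra. The algebras $A$ that occur in the applications are nonunital and typically have many ideals, both elementary and nonelementary subquotients, and many unbounded traces. We therefore allow $A$ to be an arbitrary separable AF algebra, and begin by comparing the following conditions.

\begin{enumerate}
\item[(a)] $\af$ is strongly outer (Definition~\ref{dfn-outer}).
\item[(b)] For every $\ld\in\T$, $\ep>0$ and finite dimensional $D\subset A$, there is a unitary $z\in\tilde A$ commuting with $D$ such that $\|1_D(\af(z)-\ld z)\|<\ep$.
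\item[(c)] $\af$ has the Rokhlin property.
\item[(d)] $A\rtimes_\af\Z$ has real rank zero.
\item[(e)] For every projection $a\in A$, all tracial states of $a(A\rtimes_\af\Z)a$ are invariant under the dual action.
\end{enumerate}

The implication (a) $\Rightarrow$ (c) is the $C^*$-algebraic form of Connes' Rokhlin theorem \cite{Co}. For commutative $A$ it is the classical marker lemma. After work on the shift of a UHF algebra \cite{BKRS}, Kishimoto proved it for UHF algebras \cite{K1}. It was extended to other simple algebras under restrictions on the traces or on the action on $K$-theory \cite{K2, EK, Ma}. Very recently, equivariant Jiang--Su stability was obtained for actions on simple unital stably finite nuclear $\mathcal Z$-stable algebras with arbitrary trace simplex \cite{OAI}; see also \cite{Ga}. We do not use these results. Our main theorems are the following.

\begin{thm} {\rm (Theorem~\ref{thm-Rokhlin})}
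For an automorphism $\af$ of a separable AF algebra $A$, conditions {\rm (a)--(e)} are equivalent.
\end{thm}

\begin{thm} {\rm (Theorem~\ref{thm-AF})}
The crossed product $A\rtimes_\af\Z$ is AF if and only if $\af$ is strongly outer and the following hold for every $\af$-invariant ideal $I$ of $A$:
\begin{enumerate}
\item[(K1)] if $x\in K_0(A/I)$ and $\af_*x\leq x$, then $x=0$;
\item[(K2)] the cokernel of $1-\af_*$ on $K_0(A/I)$ is torsion free.
\end{enumerate}
\end{thm}

\begin{thm} {\rm (Theorem~\ref{thm-2graph})}
Let $\Lambda$ be a row-finite $2$-graph without sources, with vertex matrices $M_1,M_2$. Then $C^*(\Lambda)$ is AF if and only if the following hold.
\begin{enumerate}
\item[(i)] $\Lambda$ has no cycles.
\item[(ii)] For every saturated hereditary $H\subset\Lambda^0$, the map $1-M_2^t$ is injective on $\Z^{\Lambda^0\setminus H}/\operatorname{im}(1-M_1^t)$, its cokernel is torsion free, and no nonzero nonnegative vector vanishes in that cokernel.
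\item[(iii)] For every vertex $v$, the eventually periodic paths are null for every invariant probability measure on $v\Lambda^\infty$.
\end{enumerate}
\end{thm}

Condition (K1) is the form that ``no loops'' takes in this generality. Theorem~\ref{thm-circle} restates the first two results for circle actions. Corollary~\ref{cor-labeled} applies them to labeled graphs, and in particular settles the question, raised by Carlsen and Kang \cite{CK}, whether Condition (K) implies real rank zero. Graphs of rank three or more are not covered by our method.

The difficulty in (a) $\Rightarrow$ (b) is uniformity. Outerness gives towers for each trace separately, and we need towers that are large for all traces at once, invariant or not. Where ranks are large we thin out the local towers at random. Where ranks are bounded we color the spectrum, and the color reduction of Cole and Vishkin \cite{CV} makes the two constructions compatible. The remaining steps use known ideas. Cocycles are solved along towers as in \cite{HO, EK}, and the small remainder is absorbed by a variant of Kishimoto's superposition argument \cite{K1}. The approximate retraction in Section 4 follows \cite{BS}. The cutting of banded operators goes back to \cite{Da}; see \cite{AL} for a related real rank zero theorem.

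Section 2 fixes notation and lists the results we quote. Section 3 constructs the towers, and Section 4 proves the Rokhlin theorem. Section 5 contains the AF criterion and its applications.

\section{Preliminaries}

\subsection{\bf AF algebras and their automorphisms}
Throughout, $A$ is a separable AF algebra, $\af$ is an automorphism of $A$, and $B=A\rtimes_\af\Z$ with implementing unitary $u$. The images of an element under the powers of $\af$ are its \emph{translates}.

\begin{dfn}\label{dfn-outer}
We call $\af$ \emph{strongly outer} if the following holds for every $k\geq1$. If $\pi$ is a factor representation of $A$ and $\pi(a)$ is a nonzero finite projection of $\pi(A)''$ for some projection $a\in A$, then there is no unitary $U\in\pi(A)''$ with $\pi\circ\af^k=\Ad U\circ\pi$.
\end{dfn}

This property passes to quotients by invariant ideals. None of the properties we study changes if $\af$ is composed with an inner automorphism. Any two dense increasing unions of finite dimensional subalgebras of $A$ are conjugate by a unitary of $\tilde A$. So we may fix finite dimensional algebras $A_1\subset A_2\subset\cdots$ whose union $\CA$ is dense and satisfies $\af(\CA)=\CA$. A finite subset of $\tilde\CA=\CA+\mathbb C1$ generates a finite dimensional algebra. Hence spectral projections, logarithms and suprema of projections exist in $\tilde\CA$, and they commute with everything that commutes with the given elements.

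\begin{notation}
(i) For $x,y\in\CA$ we write $x\preceq y$ if, for some and hence all large $m$, the numbers $\Tr\pi(x)\leq\Tr\pi(y)$ are real and so ordered for every irreducible representation $\pi$ of $A_m$. This relation is preserved by $\af$ and by cyclic permutation of factors. For projections it is Murray--von Neumann subequivalence.

(ii) For a projection $a\in A_m$, let $a^{m,K}$ be the part of $a$ in those simple summands of $A_m$ in which $a$ has rank greater than $K$.

(iii) A projection $e$ is \emph{$(W,\dt)$-independent} if $\|e\af^j(e)\|\leq\dt$ for $0<j\leq W$.

(iv) For a projection $e\in\CA$, a positive $b\in\CA$ and $t>0$, let $e[b,t]\leq e$ be the spectral projection of $ebe\in eAe$ for $[0,t]$. Then $e'=e[b,t]$ satisfies
\begin{equation}\label{eqn-cut}
\|e'be'\|\leq t,\qquad e-e'\leq t^{-1}ebe.
\end{equation}

(v) For a unitary $w$ we put $w^{(j)}=w\af(w)\cdots\af^{j-1}(w)$ and $w^{(0)}=1$.
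\end{notation}

\subsection{\bf Ultrapowers}
Fix a free ultrafilter $\omega$, and put $\CC=(\tilde A)_\omega\cap A'$. For projections $x,y\in A_\omega$ we write $x\preceq cy$ if representing projections in $\CA$ satisfy $x_n\preceq cy_n$ for $\omega$-almost all $n$. Lifting finite dimensional subalgebras and using a diagonal argument gives the following fact.

\begin{enumerate}
\item[(E)] If a unitary of $(\tilde A)_\omega$ commutes with a separable AF subalgebra, it equals $\exp(ih)$ for a self-adjoint $h$ that commutes with this subalgebra and has norm at most $\pi$.
\end{enumerate}

The central sequence algebra $\CF=(A_\omega\cap A')/\{x:xA=0\}$ is unital, and multiplication defines an equivariant $*$-homomorphism $\CF\otimes_{\max}A\to A_\omega$. We say that $\af$ has the \emph{Rokhlin property} if for each $N$ there are projections $e_0,\dots,e_{N-1},f_0,\dots,f_N\in\CF$ with sum $1$ such that $\af(e_j)=e_{j+1}$ for $j<N-1$ and $\af(f_j)=f_{j+1}$ for $j<N$.

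\subsection{\bf Results from the literature}
We write $V(C)$ for the monoid of equivalence classes of projections in $C\otimes\K$.

\begin{enumerate}
\item[(R1)] If $\theta$ is a properly outer automorphism of a von Neumann algebra with separable predual, every nonzero projection dominates nonzero projections $f$ with $\|f\theta(f)\|$ arbitrarily small \cite[Theorem 1.2.1]{Co}.
\item[(R2)] Almost commuting self-adjoint contractive matrices are close to commuting self-adjoint matrices, uniformly in their size \cite{L3}. The same therefore holds in unital AF algebras.
\item[(R3)] In a unital $C^*$-algebra of real rank zero with $K_1=0$, every unitary is a limit of unitaries with finite spectrum \cite{L1,L2}.
\item[(R4)] If $C$ has real rank zero, then $V(C)$ has the refinement property and projections lift from quotients. If $p,q\in V(C)$ agree modulo an ideal $J$, then $p+a=q+b$ for some $a,b\in V(J)$ \cite{AGOP}.
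\item[(R5)] Let $x,y$ lie in an abelian monoid with its algebraic preorder. Suppose that $x\leq ny$ for some $n$, and that $\tau(x)<1$ for every additive map $\tau$ to $[0,\infty]$ with $\tau(y)=1$. Then $(k+1)x\leq ky$ for some $k\geq1$ \cite[Proposition 2.1]{OPR}.
\item[(R6)] A positive map from $\Z^k$ to an unperforated Riesz group factors through a positive map $\Z^k\to\Z^l$ with the same kernel \cite{EHS}.
\end{enumerate}

\section{Towers in AF algebras}

In this section $\af$ is strongly outer.

\subsection{\bf Large rank}

\begin{lem}\label{lem-local}
Let $D\subset\CA$ be finite dimensional, $W\geq1$ and $\dt>0$. There are pairwise orthogonal $(W,\dt)$-independent projections $F_1,\dots,F_t\in\CA\cap D'$ whose sum $F$ satisfies $a\preceq2Fa$ for every projection $a\in D$.
\end{lem}

\begin{proof}
The summands of $D$ can be treated separately, so fix a minimal projection $a\in D$. Let $\mathcal G$ be the set of finite orthogonal sums of $(W,\dt)$-independent projections in $\CA\cap D'$ that lie under the central support of $a$ in $D$.

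Let $\tau$ be an extreme tracial state of $aAa$, and let $\pi$ be the factor representation of $A$ induced from it. Let $\mathcal M$ be the direct summand of $A^{**}$ spanned by the central supports of the representations $\pi\circ\af^j$. By strong outerness, $\af^j$ is properly outer on $\mathcal M$ for $j\neq0$. Choose a finite dimensional $D_1\subset\CA$, with unit $P$, that contains $\af^j(D)$ for $|j|\leq W$.

For any $\ep>0$, each nonzero projection $b\in P\mathcal MP\cap D_1'$ dominates a nonzero $(W,\ep)$-independent projection of this algebra. Indeed, take matrix units $e_{kl}$ of a summand of $D_1$ with $be_{11}\neq0$, and write the elements $e_{1k}\af^j(e_{l1})$ as linear combinations of unitaries $U$. Applying (R1) successively to the automorphisms $\Ad U\circ\af^j$ gives a nonzero $f\leq be_{11}$ with all $\|fe_{1k}\af^j(e_{l1})\af^j(f)\|$ as small as we like. Then $\sum_ke_{k1}fe_{1k}$ is the required projection.

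Hence $P$ is an orthogonal sum of such projections in $\mathcal M$. For small $\ep$, finitely many of them satisfy
$$\sum_k\tau(ab_k)>\tfrac34,\qquad \sum_k\tau(ab_ky_k)<\tfrac14\dt^2,\qquad\text{where } y_k=\sum_{j=1}^W\af^j(b_k).$$
By the Kaplansky density theorem and functional calculus, the same inequalities hold for some orthogonal projections $b_k\in\CA\cap D_1'$. The projections $b_k[y_k,\dt^2]$ commute with $D$, and by \eqref{eqn-cut} they are $(W,\dt)$-independent. Cutting their sum by the central support of $a$ gives $F\in\mathcal G$ with $\tau(Fa)>1/2$.

If $F,F'\in\mathcal G$, $m$ is large and $y$ is a central projection of $A_m$, then $yF+(1-y)F'\in\mathcal G$. So the affine functions $\tau\mapsto\tau(Fa)$, $F\in\mathcal G$, on the tracial states of $aAa$ form an upward directed family. Their supremum is affine and lower semicontinuous, so it attains its minimum at an extreme point, where it exceeds $1/2$. By compactness, a single $F$ satisfies $\tau(Fa)>1/2$ for all $\tau$. This gives $a\preceq2Fa$.
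\end{proof}

The point of the next result is that $c$ does not depend on $D$.

\begin{prop}\label{prop-large}
For $W,n,d\geq1$ and $\dt>0$ there is $c\in(0,1)$ with the following property. For every finite dimensional $D\subset\CA$ there are a finite dimensional algebra $D^+\supset D$ in $\CA$ and $K\geq1$ as follows. Let $a_1,\dots,a_n\in D$ be projections. Let $\CP\subset\tilde\CA$ be a partition of unity by at most $d$ projections commuting with $D^+$. Then for all large $m$ there is a $(W,\dt)$-independent projection $e\in\CA$ that commutes with $D$ and $\CP$ and satisfies
$$c\,a_k^{m,K}\preceq ea_k\qquad(1\leq k\leq n).$$
\end{prop}

\begin{proof}
Put $d_1=2^nd$ and $N=n(3W+1)$. Choose $\dt_0>0$ and $\theta\in(0,1)$ with
$$d_1W\dt_0^2\leq\tfrac12\dt^2,\qquad 2d_1WN^2\theta\leq\tfrac1{16}\dt^2,$$
and put $c=\theta/16$. Let $D_1$ be a finite dimensional algebra containing $\af^j(D)$ for $|j|\leq W$. Apply Lemma~\ref{lem-local} to $D_1$, $W$ and $\dt_0$. Let $D^+=A_{m_1}$ be so large that it contains $D_1$ and the $F_i$, and that the inequalities of the lemma hold in each of its summands. Take $K\geq4td_1\dim(D^+)/\theta$.

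Let $m\geq m_1$ with $\CP\subset A_m+\mathbb C1$. Write $x_k=a_k^{m,K}=a_kz_k$ with $z_k$ central in $A_m$. Let $\CQ$ be the partition of unity generated by $\CP$ and the $z_k$, and let $E$ be the span of $D^+\CQ$. Then $|\CQ|\leq d_1$ and $\dim E\leq\theta K/4t$. Below, $x$ denotes any of the $x_k$. Note that $x\preceq2Fx$.

We choose projections $e_i=F_ig_i$ successively, with $g_i\in\CA\cap E'$. Put $e_{<i}=\sum_{i'<i}e_{i'}$. At step $i$ consider the $N$ positive elements
$$y=x,\quad \af^{-j}(x),\quad x\af^j(e_{<i})x,\quad \af^{-j}(xe_{<i})\qquad(1\leq j\leq W),$$
and an algebra $A_{m'}\supset A_m$ containing them. In each simple summand $M_l$ of the commutant of $E$ in $1_EA_{m'}1_E$, let $g_i$ be a uniformly distributed projection of rank $\lfloor\theta l\rfloor$. For an irreducible representation $\pi$ of $A_{m'}$, the nonnegative random variable $\Tr\pi(F_ig_iy)$ has mean at most $\theta\Tr\pi(F_iy)$. Markov's inequality, applied for each $\pi$ separately, gives a choice of $g_i$ with
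\begin{equation}\label{eqn-Markov}
e_iy\preceq N\theta F_iy\quad\text{for all $N$ elements } y.
\end{equation}
Rounding costs at most $\dim E$ in the rank of $\pi(e_ix)$, and $\pi(x)$ is zero or has rank greater than $K$. Therefore $\theta F_ix\preceq e_ix+(\theta/4t)x$. So $e_0=\sum_ie_i$ satisfies
\begin{equation}\label{eqn-mass}
\tfrac14\theta x\preceq e_0x.
\end{equation}

Summing \eqref{eqn-Markov} for the first two kinds of $y$ gives $xe_0\preceq N\theta x$ and $x\af^j(e_0)\preceq N\theta x$. We now estimate $\sum_{i,i'}xe_i\af^j(e_{i'})$. The terms with $i=i'$ contribute at most $\dt_0^2xe_0$. By the third kind of $y$, the terms with $i>i'$ contribute at most $N\theta x\af^j(e_0)$. By the fourth kind, the terms with $i<i'$ contribute at most $N\theta xe_0$. With $b=\sum_{j=1}^W\af^j(e_0)$ we obtain
$$xe_0b\preceq W\dt_0^2xe_0+2WN^2\theta^2x.$$

Put $\bar b=\sum_{Q\in\CQ}QbQ$ and $e=e_0[\bar b,\dt^2/d_1]$. Since $e_0$ commutes with $D_1$ and $\CQ$, the projection $e$ commutes with $D$ and $\CQ$. Since $b\leq d_1\bar b$, it is $(W,\dt)$-independent. The elements $xe_0\bar b$ and $xe_0b$ have the same traces. So \eqref{eqn-cut} gives
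$$x(e_0-e)\preceq\tfrac12xe_0+\tfrac1{16}\theta x.$$
By \eqref{eqn-mass}, $cx_k\preceq ex_k\leq ea_k$.
\end{proof}

\subsection{\bf Bounded rank}
Let $\hat A$ be the spectrum of $A$. For a projection $x$, the function $\pi\mapsto\rk\pi(x)$ is lower semicontinuous on $\hat A$, and its support is compact and open.

\begin{lem}\label{lem-lift}
Let $D\subset\CA$ be finite dimensional and let $r\in D$ be a projection. Let $Y$ be a relatively closed subset of $\{\pi\in\hat A:\pi(r)\neq0\}$ such that $\pi\circ\af^j\notin Y$ for $\pi\in Y$ and $0<j\leq L$. For every $\ep>0$ there is an $(L,\ep)$-independent projection $g\in\CA\cap D'$ with $\pi(g)\geq\pi(r)$ for all $\pi\in Y$.
\end{lem}

\begin{proof}
Let $I$ be the ideal of $A$ generated by $rAr\cap\bigcap_{\pi\in Y}\ker\pi$. Let $i_m$ be the unit of $I\cap A_m$, and let $\bar r$ be the central support of $r$ in $D$. For large $m$, the projections $g_m=\bar r(1-i_m)$ commute with $D$ and decrease. If $\pi\in Y$, then $\pi(g_m)=\pi(\bar r)$. If $\pi\notin Y$, then $\pi(r)=0$ or $\pi(I)\neq0$, and in both cases $\pi(g_m)\to0$ strongly.

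Hence $\lim_m\varphi(g_m+\af^j(g_m))\leq1$ for every pure state $\varphi$ and $0<j\leq L$. This decreasing limit is affine and upper semicontinuous on the quasi-state space, so it is at most $1$ everywhere. By compactness, $\limsup_m\|g_m+\af^j(g_m)\|\leq1$. For nonzero projections one has $\|g+g'\|=1+\|gg'\|$, so $g=g_m$ works for large $m$.
\end{proof}

\begin{lem}\label{lem-cover}
Let $D\subset\CA$ be finite dimensional, $a\in D$ a projection, $K,L\geq1$ and $\ep>0$. Put $n=(2L+1)^2(K+1)$. There are $(L,\ep)$-independent projections $g_1,\dots,g_n\in\CA$ such that:
\begin{enumerate}
\item[(i)] for $|j|\leq L$, $\af^j(g_i)$ commutes with $D$ and with $g_{i'}$ for $i'\neq i$;
\item[(ii)] $a\prod_i(1-g_i)$ vanishes in every $\pi\in\hat A$ with $\rk\pi(a)\leq K$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the following observation. Suppose that a sequence $\pi_k$ in $\hat A$ converges to two distinct points $\pi,\pi'$ at which $a$ has finite rank. Then
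\begin{equation}\label{eqn-twolimits}
\liminf_k\rk\pi_k(a)\geq\rk\pi(a)+\rk\pi'(a).
\end{equation}
Indeed, $aAa$ maps onto $\pi(aAa)\oplus\pi'(aAa)$, and the two units lift to orthogonal projections.

Put $\rho(\pi)=\sum_{|j|\leq L}\min\{\rk\pi(\af^j(a)),K+1\}$. We treat the values $s=1,\dots,(2L+1)(K+1)$ of $\rho$ in turn, using $2L+1$ projections for each. Let $r$ be the product of $a$ with the factors $1-g_i$ chosen so far, and assume that $\pi(r)=0$ whenever $\rk\pi(a)\leq K$ and $\rho(\pi)<s$. The set
$$X=\{\pi:\ \pi(r)\neq0,\ \rk\pi(a)\leq K,\ \rho(\pi)\leq s\}$$
is closed in the compact set $\{\pi:\pi(r)\neq0\}$, and $\rho=s$ on $X$. Each term of $\rho$ is lower semicontinuous, so each is locally constant on $X$. By \eqref{eqn-twolimits}, $X$ is Hausdorff. It has a basis of compact open sets because $A$ is AF.

Join $\pi,\pi'\in X$ by an edge if $\pi'=\pi\circ\af^j$ with $0<|j|\leq L$. This graph has degree at most $2L$, and by strong outerness no point is joined to itself. The edge relation is closed. To see this, let $\pi_k\to\pi$ and $\pi_k\circ\af^j\to\pi'$ in $X$. For large $k$ we have $\rk\pi_k(\af^j(a))=\rk\pi'(a)\leq K$, and so this number also equals $\rk\pi(\af^j(a))$. Both $\pi'$ and $\pi\circ\af^j$ are limits of $\pi_k\circ\af^j$, so they coincide by \eqref{eqn-twolimits}.

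It follows that $X$ has a proper coloring by $2L+1$ clopen sets. Indeed, partition $X$ into finitely many clopen sets containing no edges, and color these one after another. At each stage, the set of points with no neighbor of a given color is open, and these $2L+1$ open sets cover $X$. So the next piece can be colored in a clopen way.

Apply Lemma~\ref{lem-lift} to the color classes one at a time. Each time, use a finite dimensional algebra containing $r$ and the translates by $|j|\leq L$ of $D$ and of all earlier $g_i$. The new product vanishes on $X$, which completes the induction.
\end{proof}

We now merge these $n$ projections into a single one.

\begin{prop}\label{prop-bounded}
Let $D\subset\CA$ be finite dimensional, $a\in D$ a projection, $K\geq1$, $1\leq W\leq L_0$ and $\ep>0$. There are commuting projections $f_j\in\CA\cap D'$, $|j|\leq L_0$, such that $\|f_j-\af^j(f_0)\|<\ep$, $f_0f_j=0$ for $0<j\leq W$, and
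$$a\prod_{|j|\leq W}(1-f_j)\leq a^{m,K}\quad\text{for all large } m.$$
\end{prop}

\begin{proof}
Let $n=(2L+1)^2(K+1)$ and $n'=\lfloor2\log_2n+2\rfloor^W$. Choose an even $L$ so large that $L_0+(n'+1)W\leq L/2$.

Consider a sequence $(x_j)$ in $\{0,\dots,n\}$ whose nonzero terms are distinct. Give each position $j$ with $x_j\neq0$ a new color. It records, for each $i=1,\dots,W$, the first binary place at which $x_j$ differs from $x_{j+i}$, together with the digit of $x_j$ in that place. There are at most $n'$ new colors. Colored positions $j$ and $j+i$ with $0<i\leq W$ get different colors, since their $i$-th records differ. Go through the new colors in order, and mark a position if no position within distance $W$ is marked yet. Marked positions are more than $W$ apart, and every $j$ with $x_j\neq0$ is within $W$ of a marked position. Whether $j$ is marked is decided by one fixed rule from the terms within distance $(n'+1)W$ of $j$.

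Apply Lemma~\ref{lem-cover} with a very small tolerance. The projections $\af^j(g_i)$, $|j|\leq L/2$, can then be perturbed slightly to commuting projections $g_{i,j}\in\CA\cap D'$ with $g_{i,j}g_{i,j'}=0$ for $j\neq j'$. On the spectrum of the unital algebra they generate, let $x_j$ be the least $i$ with $g_{i,j}=1$, or $0$ if there is none. Let $f_j$ be the indicator of the event that $j$ is marked. The $f_j$ are given by shifts of one Boolean polynomial, so $f_j$ is close to $\af^j(f_0)$. The orthogonality relations hold by construction.

The projection $r=a\prod_{|j|\leq W}(1-f_j)$ lies under $a\prod_i(1-g_{i,0})$. So it vanishes in every $\pi\in\hat A$ with $\rk\pi(a)\leq K$. Suppose that $r\leq a^{m,K}$ failed for infinitely many $m$. An ultralimit of representations of $aA_ma$ would give a representation of $aAa$ of dimension at most $K$ that does not kill $r$. One of its irreducible summands would extend to a point of $\hat A$ of the excluded kind.
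\end{proof}

\begin{prop}\label{prop-key}
For $W\geq1$ and $\dt>0$ there is $c>0$ with the following property. For every separable set $\mathcal S\subset(\tilde A)_\omega$ and every projection $a\in A_\omega$, there are projections $e,f\in A_\omega$ such that:
\begin{enumerate}
\item[(i)] all translates of $e$ and $f$ commute with $\mathcal S$ and $a$;
\item[(ii)] $e$ is $(W,\dt)$-independent and $f$ is $(W,0)$-independent;
\item[(iii)] $e$ and the $\af^j(f)$, $|j|\leq20W$, commute pairwise;
\item[(iv)] $a(1-e)\prod_{|j|\leq W}(1-\af^j(f))\preceq(1-c)a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $2c$ be the constant of Proposition~\ref{prop-large} for $n=1$ and $d=2^{40W+1}$. We work in one coordinate, so let $a$ be a projection in a finite dimensional $D\subset\CA$. Obtain $D^+$ and $K$ from Proposition~\ref{prop-large}. Next obtain the $f_j$ from Proposition~\ref{prop-bounded}, applied to $D^+$, $K$ and $L_0=20W$. Finally obtain $e$ from Proposition~\ref{prop-large}, with $\CP$ the partition generated by the $f_j$ and $m$ large.

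Put $x=a^{m,K}$ and $U=\bigvee_{|j|\leq W}f_j$. Then $a-x\leq aU$ and $2cx\preceq ae$. Averaging these two bounds gives $ca\preceq a(U\vee e)$, which is (iv). Do this in every coordinate, with $\ep\to0$. Choose the algebras $D$ to account for more and more translates of representatives of $a$ and of a countable dense subset of $\mathcal S$.
\end{proof}

\section{The Rokhlin property}

\subsection{\bf Approximate eigenunitaries}
We regard $\ld$ as a cocycle and change it by coboundaries. Each tower replaces the cocycle by one that is close to $1$ on the tower and unchanged elsewhere. For this reason errors do not accumulate.

\begin{lem}\label{lem-reset}
For each $W\geq2$ there is $\dt>0$ with the following property. Let $w\in\CC$ be a unitary with $w^{(W)}=\exp(ih)$, where $h=h^*\in\CC$ and $\|h\|\leq\pi$. Let $e\in\CC$ be a $(W,\dt)$-independent projection such that $\af^j(e)$ commutes with $w$ and $h$ for $|j|\leq2W$. Let $T$ be the support of $\sum_{j=0}^{W-1}\af^j(e)$. Then there is a unitary $v$, in the unital $C^*$-algebra generated by the translates of $e,w,h$ by $|j|<W$, such that $w'=v^*w\af(v)$ commutes with $T$ and
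$$w'(1-T)=w(1-T),\qquad\|(w'-1)T\|\leq4/W.$$
\end{lem}

\begin{proof}
Put $e_j=\af^j(e)$. If $W\dt<1/2$, the nonzero spectrum of a sum of at most $W$ consecutive $e_j$ lies within $W\dt$ of $1$. So its support belongs to $\CC$ and is within $W\dt$ of the sum. For $0\leq j\leq W$ put
\begin{equation}\label{eqn-solve}
v_{j-1}=w^{(j)}\exp\big(-i\tfrac jW\af^{j-W}(h)\big).
\end{equation}
Then $v_{-1}=v_{W-1}=1$, and $\|v_j-w\af(v_{j-1})\|\leq\pi/W$ for $0\leq j<W$. Let $T_0$ be the support of $\sum_{j=0}^{W-2}e_j$. Let $v$ be the unitary part of $1-T_0+\sum_{j=0}^{W-2}e_jv_j$, which is invertible for small $\dt$.

Both $v-1$ and $\af(v)-1$ lie in $T\CC T$, and $T$ commutes with $w$. This proves that $w'$ commutes with $T$ and equals $w$ on $1-T$. If $\dt=0$, then $w'e_j=v_j^*w\af(v_{j-1})e_j$ for $0\leq j<W$, and so $\|(w'-1)T\|\leq\pi/W$. In general this computation holds up to an error that is bounded in terms of $W$ and $\dt$ and tends to $0$ with $\dt$.
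\end{proof}

\begin{prop}\label{prop-small}
Let $\af$ be strongly outer. Let $\ld\in\T$, $W\geq2$, $\eta>0$, and let $E\subset\CA$ be finite dimensional. There are unitaries $v,w$ and a projection $r$ in $\tilde\CA\cap E'$ such that
$$\|v^*\ld\af(v)-w\|<5/W,\qquad w-1=r(w-1)r,$$
and $ra\preceq\eta a$ for every projection $a\in E$.
\end{prop}

\begin{proof}
Call a pair $(w,r)$ in $\CC$ \emph{admissible} if $w=v^*\ld\af(v)$ for a unitary $v\in\CC$, $r$ is a projection commuting with $w$, and $\|(w-1)(1-r)\|\leq4/W$. The pair $(\ld,1)$ is admissible. If $(w,r)$ is admissible and the projection $T$ of Lemma~\ref{lem-reset} commutes with $r$, then $(w',r(1-T))$ is admissible.

Take $\dt$ from Lemma~\ref{lem-reset} and $c$ from Proposition~\ref{prop-key}. Let $(w,r)$ be admissible and let $a\in A$ be a projection. Choose a logarithm $h$ of $w^{(W)}$ by (E). Apply Proposition~\ref{prop-key} to $\mathcal S=A\cup\{w,h,r\}$ and the projection $ra$. Now apply Lemma~\ref{lem-reset} four times, with the projections
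$$e,\qquad\af^{-W}(f),\qquad f,\qquad\af(f).$$

We check that this is possible. After the first application, the new $w$ commutes with $\af^j(f)$ for $|j|\leq19W$. Suppose that $w$ commutes with these translates for $|j|\leq R$. They generate an AF algebra together with $A$. So by (E), $w^{(W)}$ has a logarithm in $\CC$ that commutes with them for $|j|\leq R-W$. The next $w$ then commutes with them for $|j|\leq R-2W$. Thus the hypotheses of the lemma hold each time. The four projections $T$ commute with $r$ and with one another.

We obtain an admissible pair $(w',r')$ with
$$r'\leq r(1-e)\prod_{|j|\leq W}(1-\af^j(f)),$$
and hence $r'a\preceq(1-c)ra$. Repeat this finitely many times for one minimal projection $a$ in each summand of $E$. We reach an admissible pair with $ra\preceq\eta a$ for all projections $a\in E$. Replace $w$ by $wr+1-r$, and pass to one coordinate of suitable representing sequences.
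\end{proof}

\begin{prop}\label{prop-eigen}
If $\af$ is strongly outer, then condition {\rm (b)} holds.
\end{prop}

\begin{proof}
By a small unitary perturbation we may assume that $D\subset\CA$. Put $p=1_D$. Fix large integers $n,\ell$, then a small $\dt>0$, and let $N=n\ell+2n+2$.

\smallskip
\emph{Step 1: an independent copy of the remainder.}
Let $D_1\subset\CA$ be a finite dimensional algebra, with unit $p_1$, that contains $\af^j(D)$ for $|j|\leq2N$. Let $P\in\CA$ be a projection dominating $\af^j(p_1)$ for $|j|\leq N$. Let $D_0$ be generated by $P$ and the $\af^{-i}(D)$, $0\leq i\leq n\ell$. Pick one minimal projection $a_k$ in each summand of $D_0$. Apply Proposition~\ref{prop-large} to $D_0$ and the $a_k$, with $W=n\ell$ and $d=1$, to get $c$ and $K$. Choose $\eta$ with $(2N+1)\eta<\min\{1/K,c/2\}$.

Apply Proposition~\ref{prop-small} to $\ld^{-1}$, $W=n$, $\eta$, and an algebra $E$ containing $D_1$ and $\af^j(D_0)$ for $|j|\leq N$. Call the result $v_0,w_0,r$. Put
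$$w=1+(w_0-1)p_1,\qquad q=\bigvee_{i=0}^{2n+2}\af^i(rp_1),\qquad q^+=\bigvee_{i=0}^{n\ell}\af^{-i}(q).$$
The projection $q^+\leq P$ commutes with $D_0$, and $q^+a_k\preceq(2N+1)\eta a_k$. For large $m$, $q^+a_k$ therefore vanishes in every summand of $A_m$ in which $a_k$ has rank at most $K$. So $2q^+a_k\preceq c\,a_k^{m,K}\preceq ea_k$ for an $(n\ell,\dt)$-independent projection $e\in\CA\cap D_0'$. Hence $q^+a_k\preceq(e\wedge(1-q^+))a_k$ for all $k$. It follows that there is $s\in\CA\cap D_0'$ with
$$s^*s=q^+,\qquad ss^*\leq e\wedge(1-q^+).$$

\emph{Step 2: a matrix equation.}
Let $\kappa_k\in M_k$ send the $j$-th basis vector to the $(j+1)$-th, cyclically. For $k\in\{n,n+1\}$, let $h$ be a logarithm of $w^{(k)}$, obtained by functional calculus, with $\|h\|\leq\pi$. Put
$$y_j=w^{(j)}\af^j\big(\exp(i(1-j/k)h)\big)\qquad(0\leq j\leq k).$$
Then $y_0=y_k$ and $\|y_j-w\af(y_{j-1})\|\leq\pi/k$. Hence $V_k=\operatorname{diag}(y_0,\dots,y_{k-1})$ satisfies
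$$\|V_k^*(w\otimes1)\kappa_k\af(V_k)-\kappa_k\|\leq\pi/k.$$
Put $\kappa=1\oplus\kappa_n$. Comparing eigenvalues gives a scalar unitary $U$ with $\|\kappa-U\kappa_{n+1}U^*\|\leq2\pi/n$. The unitary $1\oplus V_n^*$ transforms $(w\oplus1_n)\kappa$ approximately into $(w\otimes1)\kappa$. The unitary $UV_{n+1}U^*$ transforms the latter approximately into $\kappa$. So $V=(1\oplus V_n^*)UV_{n+1}U^*$ satisfies
\begin{equation}\label{eqn-matrix}
\|V^*(w\oplus1_n)\kappa\af(V)\kappa^*-1\|\leq6\pi/n.
\end{equation}
The entries of $V$ commute with $D$, and the entries of $V-1$ and $\af(V)-1$ lie in $qAq$.

\smallskip
\emph{Step 3: transport to $A$.}
Put
$$S_j=\ell^{-1/2}\sum_{k=0}^{\ell-1}\af^{j+nk}(s)\quad(0\leq j\leq n),\qquad R=(1,S_0,\dots,S_{n-1}).$$
These elements commute with $D$. For $0\leq i\leq n\ell$, the source projection of $\af^i(s)$ dominates $q$, and its range projection is orthogonal to $q$. Moreover $\|\af^i(s)^*\af^{i'}(s)\|\leq\dt$ for distinct $i,i'$ in this range. So, as $\dt\to0$, the row $Rq$ is within $o(1)$ of a row $\bar R$ that commutes with $D$ and satisfies $\bar R^*\bar R=q\otimes1$. Thus $\Theta(x)=\bar Rx\bar R^*$ is a $*$-homomorphism $M_{n+1}(qAq)\to A$. It sends $(w-1)\oplus0$ to within $o(1)$ of $w-1$.

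Since $\af(S_j)=S_{j+1}$ and $\|S_n-S_0\|\leq2\ell^{-1/2}$, we have $\|\af(R)-R\kappa\|\leq2\ell^{-1/2}$. Hence the unitary $v_1=1+\Theta(V-1)$ commutes with $D$ and satisfies
$$\big\|\af(v_1)-1-\Theta(\kappa\af(V)\kappa^*-1)\big\|\leq O(\ell^{-1/2})+o(1).$$
By \eqref{eqn-matrix}, $\|v_1^*w\af(v_1)-1\|\leq6\pi/n+O(\ell^{-1/2})+o(1)$. Finally $pw=pw_0$. So for $z=v_0v_1$, the norm of $p(z^*\ld^{-1}\af(z)-1)$ exceeds this bound by at most $5/n$. Since $z$ commutes with $D$, this proves (b).
\end{proof}

\subsection{\bf Real rank zero}

\begin{lem}\label{lem-marker}
Assume {\rm (b)}, and let $N\geq1$. Then $\CF$ contains a unital invariant subalgebra $C(S)$, with $S$ zero dimensional, as follows. If $\phi$ is the homeomorphism with $\af(\chi_Z)=\chi_{\phi Z}$, there is a clopen $M\subset S$ such that $M\cap\phi^jM=\emptyset$ for $0<j\leq N$, and finitely many sets $\phi^jM$ cover $S$.
\end{lem}

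\begin{proof}
Let $\ld$ have infinite order. By (b), there is a unitary $y\in\CF$ with $\af(y)=\ld y$, represented by unitaries $y_m\in1_{A_m}A1_{A_m}\cap A_m'$ with finite spectrum. Let $J\subset\T$ be an open arc whose endpoints lie in different orbits of the rotation by $\ld$. Take it so short that $\bar J\cap\ld^j\bar J=\emptyset$ for $0<j\leq N$. Let $e\in\CF$ be the class of $(\chi_J(y_m))$.

The projection $\af^j(e)$ commutes with $y$. For $g\in C(\T)$, it acts on $g(y)$ as $1$ if $g$ vanishes outside $\ld^{-j}J$, and as $0$ if $g$ vanishes on $\ld^{-j}J$. Let $j\neq0$. The arcs $J$ and $\ld^{-j}J$ have no common endpoint. So there is a partition of unity $(g_i)$ on $\T$ such that on each $g_i(y)$ one of $e$ and $\af^j(e)$ acts as a scalar. Hence these two projections commute. In the same way $e\af^j(e)=0$ for $0<j\leq N$. Finitely many rotates of $J$ cover $\T$, so finitely many translates of $e$ have supremum $1$. Let $C(S)$ be generated by the translates of $e$, and let $\chi_M=e$.
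\end{proof}

\begin{notation}\label{not-columns}
With $S$ as above, put $A^S=C(S)\otimes A$ and $B^S=A^S\rtimes\Z$. Multiplication defines a $*$-homomorphism $\rho:B^S\to B_\omega$ that maps $A^S$ into $A_\omega$ and is the identity on $B$.

Let $M\subset S$ be any clopen set with finitely many translates covering $S$. Let $M_l$ be the set of its points with first return time $l$. The sets $\phi^jM_l$, $0\leq j<l$, partition $S$. We call the orbit segments $\{x,\phi x,\dots,\phi^{l-1}x\}$, $x\in M_l$, the \emph{columns}. The algebra $B_M$ generated by $A^S$ and $A^S(1-\chi_M)u$ is isomorphic to the finite direct sum $\bigoplus_lM_l(\mathbb C)\otimes C(M_l)\otimes A$. So $B_M$ is AF, and each of its projections is equivalent to a direct sum of projections of $A^S$.
\end{notation}

\begin{prop}\label{prop-RR0}
Assume {\rm (b)}. Then $B$ has real rank zero, and every projection of $B\otimes\K$ is equivalent to a projection of $A\otimes\K$.
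\end{prop}

\begin{proof}
Let $x=\sum_{|k|\leq r}a_ku^k$ be self-adjoint, with $x=qxq$ for a projection $q\in A$. Such elements are dense in the self-adjoint part of $B$. Apply Lemma~\ref{lem-marker} with a large even $N$, and put $M^0=M$ and $M^1=\phi^{N/2}M$. Choose a locally constant $h:S\to[0,1]$ that equals $i$ within $r$ steps of $M^i$, for $i=0,1$, and satisfies $|h\circ\phi-h|\leq(N/2-2r)^{-1}$. Let $c_i$ be the indicator of $\{h=i\}$.

Let $y_i$ be the part of $x$ that crosses into $M^i$, namely the sum of
$$\sum_{k=1}^r\ \sum_{j=0}^{k-1}\chi_{\phi^jM^i}\,a_ku^k$$
and its adjoint. Put $x'=x-y_0-y_1$. Then $y_i=c_iy_ic_i$, and
$$x'\in B_{M^0\cup M^1},\qquad x'+y_1\in B_{M^0},\qquad x'+y_0\in B_{M^1}.$$
The norms of these elements are bounded independently of $N$, and $\|[x',h]\|\to0$ as $N\to\infty$.

By (R2), there are commuting self-adjoint elements $x'',h''$ of $qB_{M^0\cup M^1}q$, with finite spectra, within $o(1)$ of $x'$ and $qh$. Let $Q=\chi_{(1/2,\infty)}(h'')$. Then $[Q,x']$, $Qc_0$ and $(q-Q)c_1$ all have norm $o(1)$. So $x$ is within $o(1)$ of
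$$Q(x'+y_1)Q+(q-Q)(x'+y_0)(q-Q).$$
This element lies in the AF algebra $QB_{M^0}Q\oplus(q-Q)B_{M^1}(q-Q)$. Applying $\rho$ and passing to a coordinate shows that $B$ has real rank zero.

If $x$ is close to a projection of $B$, then that projection is equivalent over $B_\omega$ to a direct sum of projections of $A_\omega$. Passing to a coordinate, it is equivalent to a direct sum of projections of $A$. The same argument applies to matrix algebras over $A$.
\end{proof}

\begin{thm}\label{thm-Rokhlin}
For an automorphism $\af$ of a separable AF algebra $A$, conditions {\rm (a)--(e)} are equivalent.
\end{thm}

\begin{proof}
Propositions~\ref{prop-eigen} and~\ref{prop-RR0} give (a) $\Rightarrow$ (b) $\Rightarrow$ (d). For (b) $\Rightarrow$ (c), apply Lemma~\ref{lem-marker} with $N^2$ and divide each column into blocks of lengths $N$ and $N+1$.

(c) $\Rightarrow$ (a). Suppose that $\pi\circ\af^k=\Ad U\circ\pi$, with $\pi$ and $a$ as in Definition~\ref{dfn-outer}. Approximate $U$ $*$-strongly by elements of $\pi(A)$. This shows that $\pi((\af^k(x_n)-x_n)a)\to0$ in the trace norm $\|\cdot\|_2$ for every bounded central sequence $(x_n)$. Take Rokhlin towers with $N\geq2k$. Each level is orthogonal to its image under $\af^k$ or under $\af^{-k}$, so each level has limit trace zero on $a$. But the levels sum to $1$.

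(d) $\Rightarrow$ (e). Each projection of $aBa$ is homotopic to its images under the dual action, and the projections span a dense subspace.

(e) $\Rightarrow$ (a). Suppose again that $\pi\circ\af^k=\Ad U\circ\pi$. Let $\mathcal M$ be the summand of $A^{**}$ spanned by the central supports of the $\pi\circ\af^j$. It is a finite sum of semifinite factors, and $\af^k$ is implemented on it by a unitary $U$. The translates of $U$ differ by central unitaries, and $\af^k(U)=U$. Replacing $U$ by $U^{(k)}$ and $k$ by $k^2$, we may assume that $\af(U)=U$. Summing $k$ translates of a trace gives a faithful normal semifinite invariant trace $\tau$ on $\mathcal M$.

There is a projection $a\in A$ with $0<\tau(a)<\infty$. Indeed, let $I_j$ be the ideal generated by the projections with finite image under $\pi\circ\af^j$. If $I_j\subset\ker\pi$, then $\af^{-j}(\ker\pi)\subsetneq\ker\pi$, which is impossible because $\af^k$ fixes $\ker\pi$. Since $\ker\pi$ is prime, it does not contain $\bigcap_jI_j$. Any projection of this intersection outside $\ker\pi$ will do.

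Represent $B$ in $M_k(\mathcal M)$ by sending $x\in A$ to $\operatorname{diag}(\af^{-j}(x))_{0\leq j<k}$, and $u$ to the cyclic shift with the entry $U$ in the upper right corner. The trace $\Tr\otimes\tau$ is bounded on $aBa$, and it takes the value $k\tau(axUa)$ at $axu^ka$. Since $A$ is weakly dense in $\mathcal M$, this value is nonzero for some $x\in A$. So this trace is not invariant under the dual action.
\end{proof}

\begin{remark}\label{rmk-test}
In the last step, $a$ may be replaced by an equivalent projection, by a translate, or by a subprojection of nonzero trace. So it suffices to check (e) on a family of projections such that every projection of $A$ is equivalent to a direct sum of translates of its members.
\end{remark}

\section{AF crossed products}

\subsection{\bf The criterion}

\begin{lem}\label{lem-compare}
Let $\af$ be strongly outer and let $x,y\in V(B)$. Suppose that $x$ lies in the ideal generated by $y$, and that $3\tau(x)\leq1$ for every lower semicontinuous trace $\tau$ with $\tau(y)=1$. Then $x\leq y$.
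\end{lem}

\begin{proof}
By Proposition~\ref{prop-RR0}, we may represent $x$ and $y$ by elements of $K_0(A)^+$. Apply (R5) to $2x$ and $y$ in the quotient of the monoid $K_0(A)^+$ by the relations $z=\af_*z$. Additive maps on this quotient come from traces on $B$. Using Riesz refinement, we obtain $k,R\geq1$ and $x_j\in K_0(A)^+$ with
$$2kx=\sum_{|j|\leq R}x_j,\qquad\sum_{|j|\leq R}\af_*^jx_j\leq ky.$$

Take $M\subset S$ from Lemma~\ref{lem-marker} with $N=2R$, and let $Z$ be one of the levels $\phi^iM_l$. Let $J_Z$ be the set of $j\in[-R,R]$ for which $\phi^j$ keeps each point of $Z$ in its own column. For a point of $Z$, all other $j\in[-R,R]$ lead into one adjacent column. If there are such $j$, then one of them is $j_Z\in\{R,-R\}$. Choosing the larger of two terms in each summand of some $A_m$, we can write $x=x_Z'+x_Z''$ in $K_0(A)^+$ with
$$kx_Z'\leq\sum_{j\in J_Z}x_j,\qquad kx_Z''\leq\sum_{j\notin J_Z}x_j.$$
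Put
$$\xi=\sum_Z\Big([\chi_Z\otimes x_Z']+[\chi_{\phi^{j_Z}Z}\otimes\af_*^{j_Z}x_Z'']\Big)\in V(B_M),$$
omitting the second term when $J_Z=[-R,R]$. Translation within a column does not change classes in $V(B_M)$, so
$$k\xi\leq\sum_Z\sum_{|j|\leq R}[\chi_{\phi^jZ}\otimes\af_*^jx_j]\leq k[1\otimes y].$$
Since $B_M$ is AF, $\xi\leq[1\otimes y]$. In $V(B^S)$ we have $\xi=[1\otimes x]$. Applying $\rho$ and passing to a coordinate gives $x\leq y$.
\end{proof}

\begin{lem}\label{lem-dimension}
If $\af$ is strongly outer and {\rm (K1)} and {\rm (K2)} hold for all invariant ideals, then $V(B)$ is cancellative and $K_0(B)$ is unperforated.
\end{lem}

\begin{proof}
By Proposition~\ref{prop-RR0}, every ideal of $B$ has the form $I\rtimes\Z$. So the hypotheses pass to all quotients of $B$. By the Pimsner--Voiculescu sequence, every quotient has $K_1=0$ and torsion free $K_0$. By (K1) and Proposition~\ref{prop-RR0}, nonzero projections over a quotient have nonzero $K_0$-class. In particular, $K_0(J)\to K_0(B)$ is injective for every ideal $J$.

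We use the following alternative for $p\in V(B)$ and $n\geq1$: either $nt\leq p$ for some nonzero $t$, or the ideal generated by $p$ is AF. Indeed, if the corner of $p$ has an irreducible representation of dimension at least $n$, then Glimm's lemma and real rank zero give $t$. Otherwise the corner is subhomogeneous of real rank zero. It is then a finite iterated extension of homogeneous algebras with zero dimensional spectra, and so it is AF.

\smallskip
\emph{Cancellation.} Suppose that $p\neq q$ in $V(B)$ have the same $K_0$-class. By Zorn's lemma we may pass to a quotient and assume that $p=q$ modulo every nonzero ideal. The elements $p$ and $q$ generate the same ideal, and they have the same class in its $K_0$-group. So this ideal is not AF, and there is $t\neq0$ with $4t\leq p$. Let $J$ be the ideal generated by $t$. By (R4), $p+a=q+b$ with $a,b\in V(J)$. The elements $a,b$ have the same class in $K_0(J)$, so $p+r=q+r$ for some $r\in V(J)$. By refinement, $r$ is a finite sum of elements below $t$.

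It therefore suffices to show that $X+r=Y+r$, $r\leq t$ and $4t\leq X$ imply $X=Y$. Refinement gives
$$X=z+x',\qquad Y=z+y',\qquad r=r_1+x'=r_1+y'.$$
Thus $4t\leq z+t$. Modulo the ideal generated by $z$ we get $4t\leq t$, which forces $t=0$ there. So $t$ lies in that ideal, and $3\tau(t)\leq1$ whenever $\tau(z)=1$. By Lemma~\ref{lem-compare}, $z=z_1+r_1$ for some $z_1$. Then $X=z_1+r=Y$.

\smallskip
\emph{Unperforation.} Suppose that $ng=y\geq0$ in $K_0(B)$ and $g\not\geq0$. As before, we may assume that $g\geq0$ modulo every nonzero ideal. Let $I$ be the ideal generated by $y$. Since $K_0(B/I)$ is torsion free, $g\in K_0(I)$. So $I$ is not AF, and there is $t\neq0$ with $3nt\leq y$. Let $J$ be the ideal generated by $t$. By (R4), $g=z-r$ with $z\in V(B)$ and $r\in V(J)$. Write $r=r_1+\dots+r_k$ with $r_i\leq t$. Since $nz=y+nr\geq3nr_1$, Lemma~\ref{lem-compare} gives $r_1\leq z$. Subtract $r_1$ from $z$ and from $r$, and repeat. We reach $g\geq0$, a contradiction.
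\end{proof}

\begin{thm}\label{thm-AF}
Let $\af$ be an automorphism of a separable AF algebra $A$. Then $A\rtimes_\af\Z$ is AF if and only if $\af$ is strongly outer and {\rm (K1)} and {\rm (K2)} hold for every invariant ideal of $A$.
\end{thm}

\begin{proof}
Suppose that $B$ is AF. Then $\af$ is strongly outer by Theorem~\ref{thm-Rokhlin}. Each $(A/I)\rtimes\Z$ is AF, which gives (K2). If $\af_*x\leq x$, then $x-\af_*x$ is the class of a projection over $A/I$ that vanishes in $K_0((A/I)\rtimes\Z)$. Hence $x=\af_*x$. The kernel of $1-\af_*$ is $K_1((A/I)\rtimes\Z)=0$, so $x=0$.

Conversely, assume the conditions. By Proposition~\ref{prop-RR0}, Lemma~\ref{lem-dimension} and (R4), $V(B_\omega)$ is the positive cone of an unperforated Riesz group. Every ideal of $B$ has $K_1=0$ by (K1). So by (R3), every unitary in a corner of $B_\omega$ has a logarithm of norm at most $\pi$.

Let $D\subset\CA$ be finite dimensional with unit $p$, and let $N\geq1$. The sets $D\cup\{up\}$ generate an increasing family of subalgebras with dense union. Finite dimensional subalgebras of $B_\omega$ lift. So it suffices to find a finite dimensional subalgebra of $B_\omega$ that contains $D$ and comes within $\pi/N$ of $up$.

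Take $M\subset S$ from Lemma~\ref{lem-marker}, and let $R$ be the greatest length of a column. We regard $C(S)$ as acting by multipliers on the hereditary subalgebra of $B_\omega$ generated by $A$, and we extend $\af$ as $\Ad u$. Let $\CP$ be a finite clopen partition of $S$ that refines the translates by $|j|\leq4R$ of all levels $\phi^iM_l$. Let $D_1\subset\CA$ be a finite dimensional algebra containing $\af^j(D)$ for $|j|\leq4R$. Put $E_0=\rho(C(\CP)\otimes D_1)$, with unit $e$. Then $E_0$ and $\af(E_0)$ lie in a finite dimensional algebra $E\subset\rho(A^S)$.

The inclusion $E_0\to E$ and the map $\af:E_0\to E$ induce the same map into $K_0(B_\omega)$. By (R6) and cancellation, there is a finite dimensional algebra $F$ with $E\subset F\subset B_\omega$ such that they induce the same map into $K_0(F)$. So some unitary $u'\in F$ implements $\af$ on $E_0$. The unitary
$$w=u'eu^*+1-\af(e)$$
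commutes with $\af(E_0)$ and satisfies $wup=u'p$.

For $l\leq R$, the unitary $w^{(l)}$ commutes with the translates by $|j|\leq2R$ of $D$ and of the levels. Also, $w^{(l)}-1$ lies in the corner of a projection of $A$ that dominates these translates of $p$. In this corner, the commutant of the finite dimensional algebra generated by those translates is a direct sum of corners of $B_\omega$. So $w^{(l)}=\exp(ih_l)$ with $h_l$ in this commutant and $\|h_l\|\leq\pi$. Define $v_{l,j}$ by \eqref{eqn-solve} with $W=l$ and $h=h_l$, and put
$$v=\sum_l\sum_{j=0}^{l-1}\chi_{\phi^jM_l}\,v_{l,j}.$$
This unitary commutes with $D$. It equals $1$ on the top level of each column, so $\|v^*w\af(v)-1\|\leq\pi/N$. Hence
$$\|v^*u'pv-up\|=\|(v^*w\af(v)-1)up\|\leq\pi/N.$$
The algebra $v^*Fv$ has the required properties.
\end{proof}

\subsection{\bf Circle actions, labeled graphs and $2$-graphs}

\begin{thm}\label{thm-circle}
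Let $\gm$ be a circle action on a separable $C^*$-algebra $C$ whose fixed point algebra $C^\gm$ is AF.
\begin{enumerate}
\item[(i)] $C$ has real rank zero if and only if, for every projection $p\in C^\gm$, all tracial states of $pCp$ are $\gm$-invariant.
\item[(ii)] $C$ is AF if and only if, in addition, every quotient of $C$ by a $\gm$-invariant ideal is stably finite and has $K_1=0$ and torsion free $K_0$.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $A=C\rtimes_\gm\T$ is generated as an ideal by the translates, under the dual automorphism $\af$, of a corner isomorphic to $C^\gm$. So $A$ is AF, and each of its projections is equivalent to a direct sum of translates of projections of $C^\gm$. Takai duality gives $A\rtimes_\af\Z\cong C\otimes\K$. It matches invariant ideals with invariant ideals, and the dual action restricts to $\gm$ on the corner $C$. Now (i) follows from Theorem~\ref{thm-Rokhlin} and Remark~\ref{rmk-test}. The conditions in (ii) are necessary. They imply (K1) and (K2) as in the first paragraph of the proof of Theorem~\ref{thm-AF}, and so they are sufficient.
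\end{proof}

For an amenable second countable \'etale groupoid with compact unit space, we use Neshveyev's description of traces \cite[Theorem 1.3]{Ne}. A tracial state restricts to an invariant measure $\mu$ on the unit space. If the points with nontrivial isotropy are $\mu$-null, the trace factors through the canonical conditional expectation. Moreover, every invariant probability measure $\mu$ defines a tracial state
\begin{equation}\label{eqn-isotropy}
f\mapsto\int\sum_{g\in G_x^x}f(g)\,d\mu(x).
\end{equation}

\begin{cor}\label{cor-labeled}
Let $C=C^*(E,\mathcal L,\overline{\mathcal E^0})$ be a labeled graph $C^*$-algebra as in \cite{JKK}.
\begin{enumerate}
\item[(i)] $C$ has real rank zero if and only if all its ideals are gauge-invariant.
\item[(ii)] $C$ is AF if and only if every quotient of $C$ by a gauge-invariant ideal is stably finite and has $K_1=0$ and torsion free $K_0$.
\end{enumerate}
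\end{cor}

\begin{proof}
Necessity is clear in both cases. By \cite{BCM, dCK}, $C$ is the algebra of the Renault--Deaconu groupoid of a partial local homeomorphism of a zero dimensional space. The gauge action comes from the canonical cocycle, whose kernel is an AF groupoid. Suppose that a periodic point is isolated in its orbit. Then the quotient given by the orbit closure has a gauge-invariant ideal stably isomorphic to $C(\T)$, whose spectrum is rotated by the gauge action. This contradicts the condition in (i). It also contradicts the condition in (ii), since by the Pimsner--Voiculescu sequence $K_1$ of a gauge-invariant ideal embeds in $K_1$ of the algebra.

So assume that no periodic point is isolated in its orbit. Let $\mu$ be an invariant probability measure on a compact open set $Z$, extended to the saturation of $Z$. Choose a Borel set $P$ containing exactly one point of each cycle in this saturation. The orbit of each point of $P$ meets $Z$ in an infinite set. So $Z$ contains infinitely many disjoint images of $P$ under Borel bisections, and $\mu(P)=0$. The points with nontrivial isotropy are therefore null. Hence all tracial states of the corner defined by $Z$ are gauge-invariant. Apply Remark~\ref{rmk-test} and Theorem~\ref{thm-circle}.
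\end{proof}

The same proof applies to the Boolean dynamical systems of \cite{CK}, where it is shown that Condition (K) is equivalent to all ideals being gauge-invariant.

For $2$-graphs we follow the conventions of \cite{ES}, and we put $M_i(v,w)=|v\Lambda^{e_i}w|$. An invariant measure on $v\Lambda^\infty$ is given by $\mu(\ld\Lambda^\infty)=g(s(\ld))$. Here $g$ is a nonnegative function on $\{w:v\Lambda w\neq\emptyset\}$ with $g=M_1g=M_2g$. A path $x$ is \emph{eventually periodic} if $\sigma^m(x)=\sigma^n(x)$ for some $m\neq n$ in $\mathbb N^2$.

\begin{thm}\label{thm-2graph}
Let $\Lambda$ be a row-finite $2$-graph without sources. Then $C^*(\Lambda)$ is AF if and only if the following hold.
\begin{enumerate}
\item[(i)] $\Lambda$ has no cycles.
\item[(ii)] For every saturated hereditary $H\subset\Lambda^0$, the map $1-M_2^t$ is injective on $\Z^{\Lambda^0\setminus H}/\operatorname{im}(1-M_1^t)$, its cokernel is torsion free, and no nonzero nonnegative vector vanishes in that cokernel.
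\item[(iii)] For every vertex $v$, the eventually periodic paths are null for every invariant probability measure on $v\Lambda^\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
Condition (i) is necessary by \cite{ES}, so we assume it. The edges of degree $e_1$ then form a graph without loops. Together with the vertices they generate an AF subalgebra $C_0$ of $C=C^*(\Lambda)$, in which every projection is equivalent to a direct sum of vertex projections.

Let $\gm$ be the restriction of the gauge action to the second circle. Then $C^\gm$ is the closure of the increasing union of the algebras
$$\overline{\rm span}\{s_\mu xs_\nu^*:\ \mu,\nu\in\Lambda^{ne_2},\ x\in C_0\},\qquad n\geq0.$$
Each of these is a corner of $C_0\otimes\K$. So $A=C\rtimes_\gm\T$ is AF, and each of its projections is equivalent to a direct sum of translates of vertex projections. The quotients of $C$ by $\gm$-invariant ideals are therefore the algebras $C^*(\Lambda\setminus H)$.

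As there are no cycles, $1-M_1^t$ is injective on $\Z^{\Lambda^0\setminus H}$. By \cite{Ev}, the kernel and cokernel of the map in (ii) are $K_1$ and $K_0$ of $C^*(\Lambda\setminus H)$, with the basis vectors corresponding to the vertex projections. Condition (K1) says that this $K_1$-group vanishes and that no nonzero sum of vertex projections has class zero. Hence (ii) is equivalent to (K1) and (K2) for all invariant ideals.

If (iii) holds, all tracial states of the corners $s_vCs_v$ factor through the conditional expectation of the path groupoid, and so they are $\gm$-invariant. Thus (ii) and (iii) imply that $C$ is AF, by Remark~\ref{rmk-test} and Theorems~\ref{thm-Rokhlin} and~\ref{thm-AF}.

Conversely, let $C$ be AF. Then (ii) holds, and the trace \eqref{eqn-isotropy} on $s_vCs_v$ is invariant under the whole gauge action of $\T^2$. So it vanishes on $s_\ld s_\nu^*$ for $\ld\in v\Lambda^m$ and $\nu\in v\Lambda^n$ with $m\neq n$. The sum of these values over $\ld$ and $\nu$ is the measure of $\{x\in v\Lambda^\infty:\sigma^m(x)=\sigma^n(x)\}$. This proves (iii).
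\end{proof}

\end{document}
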